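\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Def}{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\sel}{\operatorname{sel}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}

\title{Learning mixtures of product states in quasipolynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
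In {\em tomography of separable states}, an algorithm receives copies of an unknown $n$-qubit state $\rho=\sum_{j\le k}w_j\,\sigma^j_1\otimes\dots\otimes\sigma^j_n$ and must describe it to within $\epsilon$ in trace norm. Polynomially many copies suffice if exponential time is allowed. Efficient algorithms were known for a single component, for pure components, and under conditioning assumptions. For arbitrary mixed components we know of no earlier subexponential algorithm, even when $k=2$.

This paper gives an algorithm for all such mixtures. It runs in time $n^{O(\log n\cdot\log(k/\epsilon))}$, with no assumption on separation, rank or weights. If every weight is at least $w_{\min}$, the time is $n^{O(\log(1/(\epsilon w_{\min})))}$; for equal weights and constant $\epsilon$, a smaller order of exponent would give faster algorithms for sparse parity with noise. Only single-qubit measurements are used, and the results extend to every fixed local dimension.

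The method loosely resembles the signature-set approach that Arora, Bhaskara, Ge and Ma introduced for dictionary learning.
\end{abstract}
\newpage

\section{Introduction}

A state of $n$ qubits is {\em separable} if it can be prepared with local operations and shared classical randomness. Equivalently, it has the form
\begin{equation}\label{eq:model}
\rho=\sum_{j=1}^k w_j\sigma^j,\qquad \sigma^j=\sigma^j_1\otimes\dots\otimes\sigma^j_n,
\end{equation}
where the $w_j$ are probabilities and each $\sigma^j_i$ is a $2\times2$ density matrix. We call this a {\em mixture of $k$ product states}. It describes a device whose qubits are independent once some global classical variable, such as a calibration setting or an external field, is fixed. The learning problem is to produce a classical description of $\rho$ from copies of it.

General tomography needs exponentially many copies~\cite{HHJ}. For the states~(\ref{eq:model}), hypothesis selection over a net~\cite{BO} needs only $\poly(nk/\epsilon)$ copies, but it takes exponential time. Efficient algorithms cover several special cases. When all components are pure, every prefix of the qubits has a reduced state of rank at most $k$, and the sequential disentangling method of Cramer et al.~\cite{CPF} applies. A single mixed component already has exponential rank, which defeats that method. The state~(\ref{eq:model}) is also a matrix product operator, and such operators can be reconstructed from local data~\cite{BGCP,FGL}. Those guarantees depend on singular values of maps built from the state, and these values can be arbitrarily small here. Recently Bakshi et al.~\cite{BBK} showed how to find the pure product state closest to an arbitrary state. Arulandu et al.~\cite{ADKL} showed how to learn one mixed product state under a small amount of corruption.

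When all the $\sigma^j_i$ are diagonal, the problem is that of learning a mixture of product distributions, in the model of Kearns et al.~\cite{KMR}. Feldman, O'Donnell and Servedio~\cite{FOS} solved this in time $(n/\epsilon)^{O(k^3)}$ with no assumption on the components. Chen and Moitra~\cite{CM} reduced the exponent to $O(k^2)$. However, running a classical learner on the outcomes of a fixed measurement does not solve the quantum problem. For example, take the pure qubit state with Bloch vector $(1,1,1)/\sqrt3$, and a second state obtained by shrinking this vector by a factor $1-n^{-3/4}$. The $n$-th tensor powers of these states are almost perfectly distinguishable. Yet measuring each qubit along a random Pauli axis gives outcome distributions at distance $O(n^{-1/4})$.

This leaves open the quantum counterpart of the question answered in~\cite{FOS}: can mixtures of product states be learned efficiently, with no assumption on the components? To our knowledge no subexponential algorithm was known even for $k=2$. We give a quasipolynomial algorithm that remains so when $k$ and $1/\epsilon$ are polynomial in $n$.

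Our method loosely resembles the dictionary learning algorithm of Arora, Bhaskara, Ge and Ma~\cite{ABGM}. They enumerate small sets of coordinates to find {\em signature sets}, each of which detects one hidden feature. Averaging the samples that pass such a test expands a small set into a rough estimate of a whole dictionary column, and an extremal criterion discards false candidates. The rough estimate then yields a better detector, and a second conditional average yields an accurate answer. We borrow their terms {\em signature} and {\em expansion}, and we too pass from small sets to rough estimates, then to a detector, then to accurate conditional averages. Two of their conveniences are absent here. Their features overlap little, so their detectors almost never err, whereas ours must err often. Also, they can test a sample and then use it, whereas a test disturbs a quantum state.

\subsection{How to define learning a mixture?}

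One could ask for the parameters $w_j$ and $\sigma^j_i$, but $\rho$ does not determine them. Even a single maximally mixed qubit has infinitely many decompositions. One could instead ask only for local expectation values. These are easy to estimate, but they need not determine the global behavior of the state. We therefore ask for closeness in trace norm, which controls every measurement on all $n$ qubits.

A dense matrix is too large to write down, so the output needs a compact format. Ours is an explicit real linear combination of product operators. From it one can compute the expectation of any product observable, any small marginal, or the overlap with any matrix product state, in time polynomial in the sizes of the descriptions.

\paragraph{Relation to earlier techniques.} Several ingredients come from elsewhere.
Sweeping through the sites while keeping a short list of candidates is used in~\cite{BBK}. Alternating between local polynomial fits and new warm starts is used for Gaussian mixtures by Gatmiry, Kelner and Lee~\cite{GKL}. Finding an approximate eigenbasis first and measuring in it afterwards follows~\cite{ADKL}. Our selection rule is a $\rho$-estimator in the sense of Baraud, Birg\'e and Sart~\cite{BBS}, and our likelihood step is the vertex direction method for mixtures (see~\cite{Lin}). Mapping a disc into a thin neighborhood of a segment is a device of Barvinok~\cite{Bar}, and three-circles arguments were used for population recovery by Moitra and Saks~\cite{MS}. The main new step is the reconstruction in Section~\ref{sec:qubits}, and in particular Lemmas~\ref{lem:site} and~\ref{lem:growth}.

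\section{Definitions and Results}\label{sec:results}

We write $\norm{\cdot}_1$, $\norm{\cdot}_2$ and $\norm{\cdot}$ for the trace, Hilbert--Schmidt and operator norms, and $\langle A,B\rangle=\tr A^\dagger B$. A probability distribution is identified with a diagonal density matrix. For two product states, or two product distributions, define
\[
D(\sigma,\tau)=\sum_{i}\norm{\sqrt{\sigma_i}-\sqrt{\tau_i}}_2^2 .
\]
Each summand is at most $2$, and $\sqrt D$ is a metric. We assume $n\ge2$ and $\epsilon\le1/2$. The algorithm knows an upper bound $k$ on the number of components, and all $w_j$ are positive. Running times count arithmetic operations on real numbers. A square root, a diagonalization of a single-site matrix, and a measurement of one site each have unit cost.

\begin{Def}[$\epsilon$-equivalent description]
An {\em $\epsilon$-equivalent description} of $\rho$ is a list of real numbers $c_r$ and Hermitian single-site matrices $H_{r,i}$ such that $\hat\rho=\sum_r c_r\bigotimes_iH_{r,i}$ satisfies $\norm{\hat\rho-\rho}_1\le\epsilon$.
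\end{Def}

\subsection{Qubits}

\begin{theorem}[Qubit Case]\label{thm:main}
Let $\rho$ be any mixture of at most $k$ product states on $n$ qubits. With probability at least $0.99$, Algorithm~\ref{alg:main} outputs an $\epsilon$-equivalent description of $\rho$. It uses only single-qubit measurements, and its time and number of copies are
\begin{enumerate}
\item $n^{O(\log(1/(\epsilon w_{\min})))}$, if it is given a lower bound $w_{\min}$ on the weights;
\item $n^{O(\log n\cdot\log(k/\epsilon))}$, with no condition on the weights.
\end{enumerate}
\end{theorem}

Section~\ref{sec:qubits} contains the proof. It uses the following classical subroutine, which is proved in Section~\ref{sec:rough}. The subroutine gives only rough estimates: the list elements may be at total variation distance close to $1$ from the components.

\begin{Prop}[Rough estimates]\label{prop:rough}
Fix an alphabet $\Sigma$, and let $0<\omega\le1/(2k)$. Suppose we can sample from a mixture $M=\sum_jw_jP^j$ of at most $k$ product distributions on $\Sigma^n$. In time $n^{O(\log(k/\omega))}\poly(\log(1/\delta))$ we can compute a list that, with probability at least $1-\delta$, has the following properties. It consists of at most $k$ product distributions, and for every $j$ with $w_j\ge\omega$ it contains some $Q$ with
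\[
D(P^j,Q)\le C_0\ln(2k/w_j).
\]
Here $C_0$ is an absolute constant.
\end{Prop}

\noindent{\em Remark:} For equal weights and small constant $\epsilon$, the first bound in Theorem~\ref{thm:main} is $n^{O(\log k)}$. This meets the barrier known from the classical problem~\cite{FOS,CM}. Indeed, for $T\subseteq[n]$ of size $s$, the distribution $2^{-n}(1+\frac12\prod_{i\in T}x_i)$ on $\{\pm1\}^n$ is an equal mixture of $2^{s-1}$ product distributions. Evaluating the diagonal of $\hat\rho$ at random pairs of neighboring points reveals $T$. So an exponent $o(\log k)$ would find $s$-sparse noisy parities in time $n^{o(s)}$, which is not known to be possible.

\medskip\noindent{\em Remark:} The theorem has three limitations. The operator $\hat\rho$ need not be positive semidefinite, so it is not a recipe for preparing the state. The input must be exactly of the form~(\ref{eq:model}). Finally, we do not know whether the factor $\log n$ in the second exponent is needed.

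\subsection{Larger local dimension}

\begin{theorem}\label{thm:general}
For every fixed $q\ge2$, Theorem~\ref{thm:main} holds for mixtures of product states on $(\mathbb C^q)^{\otimes n}$, using single-site measurements. The constants in the exponents depend on $q$.
\end{theorem}

The changes needed for Theorem~\ref{thm:general} are given in Section~\ref{sec:general}.

\section{Learning Mixtures of Qubit Product States}\label{sec:qubits}

Suppose first that one known product state $\tau$ is close to every component. Substitute $\sigma^j_i=\tau_i+(\sigma^j_i-\tau_i)$ in~(\ref{eq:model}) and multiply out. This writes $\rho$ as a sum over sets $S$ of qubits, and the term for $S$ depends only on the reduced state on $S$. One expects the large sets to matter little, and the small ones can be enumerated.

In general there is no such $\tau$, so we would like to sort the copies among several {\em centers} and treat each group separately. Two things go wrong. Sorting a copy requires a measurement, which changes it. Moreover, the components may form long chains without gaps, so sorting cannot be reliable. A copy goes to a center at distance $D$ with probability about $e^{-cD}$ for a small $c$, while our bound on the error of the truncated expansion grows like $e^{CD}$ for a large $C$.

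We avoid the first problem by never using a post-measurement state. If $\{E_\ell\}$ is the POVM that does the sorting, we use the exact identity $\rho=\sum_\ell\rho E_\ell$. The pieces $\rho E_\ell$ are not even Hermitian, but their marginals can be estimated. For the second problem, we let the sorting measurement ignore most qubits, which makes the expansion of each piece converge. We then replace sharp truncation by a smooth cutoff, which makes the constant $C$ as small as we wish.

Section~\ref{sec:detector} builds the centers and the POVM. Section~\ref{sec:signatures} bounds the expansion. Sections~\ref{sec:equiv} and~\ref{sec:weights} sum it and finish the proof. Throughout, $\omega\le 1/(2k)$ is a weight threshold to be chosen at the end.

\subsection{Centers and Detectors}\label{sec:detector}

The {\em Pauli measurement} of a qubit is the POVM with the six elements $(I\pm W)/6$, where $W$ ranges over the three Pauli matrices. Applying it to every qubit of $\rho$ gives a sample from a mixture of product distributions with weights $w_j$. Let $\{Q^a\}$ be the list that Proposition~\ref{prop:rough} returns for this mixture.

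For each $a$ and $i$, define $\hat r\in\R^3$ by $\hat r_W=3(Q^a_i(W,+)-Q^a_i(W,-))$, and let $\cB^a_i$ be an eigenbasis of $\sum_W\hat r_WW$. Measuring each qubit $i$ of $\rho$ in the basis $\cB^a_i$ again gives a mixture of product distributions with weights $w_j$. Let $\{Q^{a,b}\}_b$ be the list returned for it.

\begin{Def}[Center]
A {\em label} is a pair $\ell=(a,b)$ as above. Its {\em center} $\tau^\ell$ is the product state whose $i$-th factor is diagonal in $\cB^a_i$, with diagonal $Q^{a,b}_i$.
\end{Def}

We run Proposition~\ref{prop:rough} with $\delta=1/(200(k+1))$, and assume from now on that all runs succeed. There are then at most $k^2$ labels.

\begin{Lem}\label{lem:center}
Let $\sigma$ be a product state. Let $P$ and $P^a$ be its outcome distributions under the Pauli measurement and under the bases $\cB^a_i$. Then
\[D(\sigma,\tau^{a,b})\le72\,D(P,Q^a)+2\,D(P^a,Q^{a,b}).\]
\end{Lem}

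\begin{proof}
Fix a qubit and drop its index. The Bloch vector $r$ of $\sigma$ satisfies $r_W=3(P(W,+)-P(W,-))$. Hence $\norm{r-\hat r}_2\le3\norm{P-Q^a}_1\le6\norm{\sqrt P-\sqrt{Q^a}}_2$. In the basis $\cB^a$, the matrix $\sigma$ has diagonal $p=P^a$ and some off-diagonal entry $u$. Here $2|u|$ is the distance from $r$ to the axis of the basis, and that axis contains $\hat r$. So $|u|\le3\norm{\sqrt P-\sqrt{Q^a}}_2$.

Let $\sqrt\sigma$ have diagonal $(\alpha_0,\alpha_1)$ and off-diagonal entry $v$. Squaring gives $p_s=\alpha_s^2+|v|^2$ and $u=(\alpha_0+\alpha_1)v$. Since $\tr\sqrt\sigma\ge1$, we get $|v|\le|u|$. Also $|\sqrt{p_s}-\alpha_s|\le|v|$. Therefore $\norm{\sqrt\sigma-\operatorname{diag}\sqrt p}_2^2\le4|u|^2$, and
\[\norm{\sqrt\sigma-\sqrt{\tau^{a,b}}}_2^2\le8|u|^2+2\norm{\sqrt{P^a}-\sqrt{Q^{a,b}}}_2^2 .\]
Summing over the qubits proves the lemma.
\end{proof}

To choose a label from one copy we need a rule that picks a nearby list element from one sample. The proof of the next lemma is in Appendix~\ref{app:select}.

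\begin{Lem}\label{lem:select}
Let $Q^1,\dots,Q^m$ be product distributions on a finite product space. There is a map $\sel$ from this space to $[m]$, computable in polynomial time, such that for every product distribution $P$ and every $a$,
\[
\Pr_{y\sim P}[\sel(y)=a]\le m\exp\Big(\tfrac12\min_{a'}D(P,Q^{a'})-2^{-11}D(P,Q^a)\Big).
\]
\end{Lem}

For a product distribution $Q$, its {\em thinning} $\tilde Q$ keeps each coordinate with probability $1/16$ and otherwise replaces it by a blank symbol $\perp$. Note that $D(\tilde P,\tilde Q)=D(P,Q)/16$.

\begin{Def}[Detector]\label{def:detector}
Let $\{M^a_{i,y}\}_{y\in\cY}$ be the following nine-outcome POVM on qubit $i$. With probability $1/16$ make the Pauli measurement, with probability $1/16$ measure in $\cB^a_i$, and otherwise output $\perp$. For a record $y\in\cY^n$, let $y'$ keep only the Pauli outcomes and let $y''$ keep only the $\cB^a$ outcomes, with $\perp$ elsewhere.

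Put $e_{a,b}(y)=1$ if the rule $\sel$ for the list $\{\tilde Q^{a'}\}_{a'}$ maps $y'$ to $a$, and the rule for the list $\{\tilde Q^{a,b'}\}_{b'}$ maps $y''$ to $b$. Otherwise put $e_{a,b}(y)=0$. The {\em detector} of the label $(a,b)$ is
\[E_{a,b}=\sum_{y\in\cY^n}e_{a,b}(y)\bigotimes_iM^a_{i,y_i}.\]
\end{Def}

\begin{Lem}\label{lem:detector}
The detectors form a POVM. There is an absolute constant $\beta\in(0,1]$ such that, for every label $\ell$ and every $j$ with $w_j\ge\omega$,
\[
\tr(\sigma^jE_\ell)\le\frac{2k^2}{w_j}\,e^{-2\beta D(\sigma^j,\tau^\ell)} .
\]
\end{Lem}

\begin{proof}
The function $\sum_be_{a,b}(y)$ is the indicator that $y'$ is mapped to $a$. The POVM that produces $y'$ does not depend on $a$. So summing over $b$ and then over $a$ gives $\sum_\ell E_\ell=I$.

Fix $\ell=(a,b)$, and define $P$ and $P^a$ from $\sigma^j$ as in Lemma~\ref{lem:center}. Under $\sigma^j$, the strings $y'$ and $y''$ have distributions $\tilde P$ and $\tilde P^a$. Let $x=\max\{D(P,Q^a),D(P^a,Q^{a,b})\}$. Apply Lemma~\ref{lem:select} to the string that corresponds to the larger term. Together with the guarantee of Proposition~\ref{prop:rough}, this gives
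\[
\tr(\sigma^jE_\ell)\le k\,(2k/w_j)^{C_0/32}\exp(-2^{-15}x).
\]
The left side is at most $1$, so the bound stays valid when the right side is raised to the power $\theta=\min\{1,32/C_0\}$. By Lemma~\ref{lem:center}, $x\ge D(\sigma^j,\tau^\ell)/74$. The claim follows with $2\beta=2^{-15}\theta/74$.
\end{proof}

\subsection{Signatures}\label{sec:signatures}

The next definition is our substitute for a conditional average over the samples that pass a test.

\begin{Def}[Signature]
The {\em signature} of an operator $X$ for the label $\ell$ on the set $S\subseteq[n]$ is the $2^{|S|}\times2^{|S|}$ matrix $\sig_{\ell,S}(X)=\tr_{S^c}(XE_\ell)$.
\end{Def}

\begin{Lem}\label{lem:estimate}
With probability at least $0.995$, all signatures $\sig_{\ell,S}(\rho)$ with $|S|\le d$ can be estimated to trace norm error $\zeta$. This takes $\poly(n^d,k,1/\zeta)$ time and copies, and uses single-qubit measurements.
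\end{Lem}

\begin{proof}
Let $\ell=(a,b)$, and write $M_{y_S}=\bigotimes_{i\in S}M^a_{i,y_i}$. Then
\[
\sig_{\ell,S}(\rho)=\sum_{y_S}Y_{y_S}M_{y_S},\qquad
Y_{y_S}=\sum_{y_{S^c}}e_\ell(y_S,y_{S^c})\,\tr_{S^c}\big(\rho\,(I\otimes M_{y_{S^c}})\big).
\]
Fix $y_S$ and a Pauli string $W$ on $S$. On a fresh copy, measure $W$ qubit by qubit, and apply the POVM $M^a_i$ to each $i\notin S$ to get $y_{S^c}$. The value of $W$ times $e_\ell(y_S,y_{S^c})$ lies in $[-1,1]$ and has mean $\tr(WY_{y_S})$.

If all these means are estimated to within $\zeta/36^d$, then each $Y_{y_S}$ is known to within $4^d\zeta/36^d$ in trace norm. There are at most $9^d$ strings $y_S$, and $\norm{M_{y_S}}\le1$. Hoeffding's inequality and a union bound finish the proof.
\end{proof}

We now expand signatures into operators on all $n$ qubits. For a product state $\tau$, let $\cT_i(X)=\tr(X)\tau_i$. For a matrix $Y$ on the qubits in $S$, define
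\[
\Ex_{\tau,S}(Y)=\Big[\bigotimes_{i\in S}(\id-\cT_i)\Big](Y)\ \otimes\bigotimes_{i\notin S}\tau_i .
\]
Partial traces do not increase the trace norm, so $\norm{\Ex_{\tau,S}(Y)}_1\le2^{|S|}\norm Y_1$. For $z\in\mathbb C$, let $\Pi^\tau_z=\bigotimes_i\big(z\cdot\id+(1-z)\cT_i\big)$. Multiplying out gives
\begin{equation}\label{eq:series}
\Pi^{\tau^\ell}_z(XE_\ell)=\sum_{S\subseteq[n]}z^{|S|}\,\Ex_{\tau^\ell,S}\big(\sig_{\ell,S}(X)\big).
\end{equation}
At $z=1$ this polynomial equals $XE_\ell$, which is what we want to learn. Its low-order coefficients are what Lemma~\ref{lem:estimate} provides. To pass from one to the other we bound the polynomial on a disc of radius larger than $1$. We do this on one site first, in a form that survives tensor products.

\begin{Lem}\label{lem:site}
Let $\sigma,\tau$ be states of one site, of any dimension, and let $h=\norm{\sqrt\sigma-\sqrt\tau}_2$. Let $\{M_y\}_{y\in\cY}$ be a POVM with $M_\perp=\frac78I$, and let $P(y)=\tr\sigma M_y$. For every $|z|\le3/2$ there is a matrix $\Omega\succeq0$ with $\tr\Omega\le e^{106h^2}$ such that the following holds. For every function $e:\cY\to\mathbb C$ and every matrix $O$,
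\[
\big|\tr\big(O\,\Pi^\tau_z(\sigma E)\big)\big|^2\le\E_P|e|^2\cdot\tr(\Omega\,O^\dagger O),\qquad\text{where }E=\sum_ye(y)M_y .
\]
\end{Lem}

\begin{proof}
Let $A=\sqrt\sigma$, $\bar e=\E_Pe$ and $E_0=E-\bar eI$, so that $\tr\sigma E_0=0$. With $\sigma_z=z\sigma+(1-z)\tau$ we have
\[\Pi^\tau_z(\sigma E)=\bar e\,\sigma_z+z\,\sigma E_0 .\]

We first use the blank outcome to show that $E_0$ is small. Let $E'=\sum_{y\ne\perp}(e(y)-\bar e)M_y$. Then $E'-E_0$ is a multiple of $I$, and $AE_0$ is orthogonal to $A$. Hence $\norm{AE_0}_2\le\norm{AE'}_2$. Since $\sum_{y\ne\perp}M_y=I/8$, the operator Cauchy--Schwarz inequality (Appendix~\ref{app:ineq}) gives $E'E'^\dagger\preceq\frac18\sum_{y\ne\perp}|e(y)-\bar e|^2M_y$. So $\norm{AE_0}_2^2\le\frac18\Var_P(e)$.

For every scalar $c$ we have $|\tr(O\sigma E_0)|=|\tr((O-cI)A\cdot AE_0)|\le\norm{(O-cI)A}_2\norm{AE_0}_2$. Now use Cauchy--Schwarz with $|\bar e|^2+\Var_P(e)=\E_P|e|^2$ and $|z|^2/8\le1/3$. This gives
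\begin{equation}\label{eq:site1}
\big|\tr\big(O\,\Pi^\tau_z(\sigma E)\big)\big|^2\le\E_P|e|^2\cdot\Big(|\tr O\sigma_z|^2+\tfrac13\norm{(O-cI)A}_2^2\Big).
\end{equation}

It remains to bound the last factor for a good choice of $c$. Let $\xi=\sqrt\tau-A$, $t=1-z$ and $G=A+t\xi$. Then $\xi$ is Hermitian, $\norm\xi_2^2=h^2\le2$, $\langle A,\xi\rangle=-h^2/2$ and $|t|\le5/2$. Expanding $\tau=(A+\xi)^2$ shows that
\[\sigma_z=G^2+(t-t^2)\xi^2,\qquad |t-t^2|=|t||z|\le4 .\]
Let $\nu=\norm G_2^2=1+(|t|^2-\operatorname{Re}t)h^2$. Since $-\frac14\le|t|^2-\operatorname{Re}t\le9$, we have $\frac12\le\nu\le1+9h^2$. Choose $c=\langle G^\dagger,OG\rangle/\nu$, and let $R=OG-cG^\dagger$. Then $R$ is orthogonal to $G^\dagger$, so
\begin{equation}\label{eq:pyth}
\norm{OG}_2^2=\nu|c|^2+\norm R_2^2 .
\end{equation}
Since $\tr(OG^2)=\nu c$ and $|\tr(O\xi^2)|\le h\norm{O\xi}_2$,
\[
|\tr O\sigma_z|^2\le\big(\nu|c|+4h\norm{O\xi}_2\big)^2\le(1+h^2)\big(\nu^2|c|^2+16\norm{O\xi}_2^2\big).
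\]
Next, $(O-cI)A=R-tO\xi+c\bar t\xi$. Using $|t|^2\le7$ and $1\le2\nu$,
\[
\tfrac13\norm{(O-cI)A}_2^2\le\norm R_2^2+7\norm{O\xi}_2^2+14h^2\nu|c|^2 .
\]
Add these two bounds. The coefficient of $\nu|c|^2$ is at most $(1+h^2)(1+9h^2)+14h^2\le1+42h^2$, and the coefficient of $\norm{O\xi}_2^2$ is at most $55$. By~(\ref{eq:pyth}), the last factor in~(\ref{eq:site1}) is at most
\[
(1+42h^2)\norm{OG}_2^2+55\norm{O\xi}_2^2=\tr(\Omega\,O^\dagger O),\qquad\Omega=(1+42h^2)GG^\dagger+55\xi^2 .
\]
Finally, $\tr\Omega\le(1+42h^2)(1+9h^2)+55h^2\le e^{106h^2}$.
\end{proof}

\begin{Lem}\label{lem:growth}
Let $\sigma,\tau$ be product states, let $E$ be a detector, and let $F(z)=\Pi^\tau_z(\sigma E)$. Then
\begin{enumerate}
\item $\norm{F(z)}_1\le\sqrt{\tr\sigma E}$ for $z\in[0,1]$;
\item $\norm{F(z)}_1\le\sqrt{\tr\sigma E}\cdot e^{53D(\sigma,\tau)}$ for $|z|\le3/2$.
\end{enumerate}
\end{Lem}

\begin{proof}
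For $z\in[0,1]$, the map $\Pi^\tau_z$ is a convex combination of maps that trace out some sites and put $\tau$ in their place. So it does not increase the trace norm. Also $\norm{\sigma E}_1\le\norm{\sqrt\sigma}_2\norm{\sqrt\sigma E}_2\le\sqrt{\tr\sigma E}$, because $E^2\preceq E$. This proves the first part.

For the second part, fix $z$ and apply Lemma~\ref{lem:site} at each site $i$. It gives a bilinear form in $(e,O)$ of norm at most $1$ with respect to the Hilbert seminorms $(\E_{P_i}|e|^2)^{1/2}$ and $\tr(\Omega_iO^\dagger O)^{1/2}$. Such a form vanishes on null vectors, so it descends to the quotient Hilbert spaces. There its norm is the operator norm of its matrix in orthonormal bases, and this norm is multiplicative under tensor products.

Hence the inequality of Lemma~\ref{lem:site} holds for all functions $e$ on $\cY^n$ and all operators $O$ on $n$ sites, with $P=\bigotimes_iP_i$ and $\Omega=\bigotimes_i\Omega_i$. Take $e$ to be the $0/1$ function that defines $E$, so that $\E_P|e|^2=\tr\sigma E$. For $\norm O\le1$ we have $\tr(\Omega O^\dagger O)\le\prod_i\tr\Omega_i\le e^{106D(\sigma,\tau)}$. Taking the supremum over such $O$ gives the claim.
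\end{proof}

\subsection{Getting an Equivalent State}\label{sec:equiv}

Truncating~(\ref{eq:series}) at degree $d$ gives an error of order $(2/3)^d\sqrt{\tr\sigma E}\,e^{53D}$. The factor $e^{53D}$ overwhelms the decay in Lemma~\ref{lem:detector}. The following lemma removes this mismatch by also using the bound on $[0,1]$.

\begin{Lem}\label{lem:sum}
For each $\kappa\in(0,1]$ there are constants $c,C>0$ with the following property. For every $d$ one can compute in time $\poly(d)$ weights $\gamma_0,\dots,\gamma_d\in[0,1]$ such that, whenever a matrix polynomial $F(z)=\sum_sF_sz^s$ satisfies $\norm{F}_1\le U$ on $[0,1]$ and $\norm F_1\le Ue^B$ on $|z|\le3/2$, with $B\ge0$, we have
\[
\Big\lVert F(1)-\sum_{s\le d}\gamma_sF_s\Big\rVert_1\le Ce^{-cd}\,Ue^{\kappa B}.
\]
\end{Lem}

\begin{proof}
By duality we may assume that $F$ is scalar. Let $r=\kappa^2/9$. We first show that $|F|\le Ue^{\kappa B}$ at all points within distance $r$ of $[0,1]$.

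The map $J(\zeta)=\frac12+\frac14(\zeta+\zeta^{-1})$ sends the unit circle onto $[0,1]$, and sends the circle $|\zeta|=2$ into $|z|\le9/8$. Every $z$ equals $J(\zeta)$ for some $\zeta$ with $|\zeta|=e^t$ and $t\ge0$, and then $|z|+|z-1|=\cosh t$. If $z$ is within $r$ of the segment, then $\cosh t\le1+2r$, so $t\le2\sqrt r\le\ln2$. The three-circles theorem for $F\circ J$ gives $|F(z)|\le Ue^{Bt/\ln2}\le Ue^{\kappa B}$.

Now fix a rational $\alpha\in(0,1)$ with $L:=-\ln(1-\alpha)\ge2/r$, and let
\[\phi(x)=-\frac{\ln(1-\alpha x)}{L},\qquad R=\frac{1+\alpha}{2\alpha}>1 .\]
For $|x|\le R$, the number $1-\alpha x$ has positive real part and modulus in $[\frac{1-\alpha}2,2]$. Therefore $|\operatorname{Im}\phi(x)|\le\frac{\pi}{2L}$ and $-\frac{\ln2}L\le\operatorname{Re}\phi(x)\le1+\frac{\ln2}L$. So $\phi(x)$ is within $2/L\le r$ of $[0,1]$.

By Cauchy's estimate, the Taylor coefficients of $F\circ\phi=\sum_tH_tx^t$ satisfy $|H_t|\le Ue^{\kappa B}R^{-t}$. Since $\phi(1)=1$,
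\[\Big|F(1)-\sum_{t\le d}H_t\Big|\le Ue^{\kappa B}\,\frac{R^{-d}}{R-1}.\]
Let $\gamma_s$ be the sum of the coefficients of $x^0,\dots,x^d$ in $\phi(x)^s$. Because $\phi(0)=0$, we have $\sum_{t\le d}H_t=\sum_{s\le d}\gamma_sF_s$. The coefficients of $\phi$ are nonnegative and sum to $1$, so $\gamma_s\in[0,1]$.
\end{proof}

Apply the lemma with $\kappa=\beta/53$, so that $c$ and $C$ are absolute constants; we may take $C\ge1$. Set
\[
d=\Big\lceil\frac1c\ln\frac{6Ck^4}{\epsilon}\Big\rceil=O(\log(k/\epsilon)),\qquad\Gamma=k^2(3n)^d,
\]
and define the linear map
\begin{equation}\label{eq:Lambda}
\Lambda(X)=\sum_\ell\sum_{|S|\le d}\gamma_{|S|}\,\Ex_{\tau^\ell,S}\big(\sig_{\ell,S}(X)\big).
\end{equation}
We have $\sum_\ell\sum_{|S|\le d}2^{|S|}\le\Gamma$. This has two consequences. First, $\norm{\Lambda(X)}_1\le\Gamma\norm X_1$ for every $X$. Second, an error of $\zeta$ in each signature changes~(\ref{eq:Lambda}) by at most $\Gamma\zeta$.

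\begin{Lem}\label{lem:bias}
We have $\sum_{j:\,w_j\ge\omega}w_j\norm{\Lambda(\sigma^j)-\sigma^j}_1\le\epsilon/3$.
\end{Lem}

\begin{proof}
Fix $j$ with $w_j\ge\omega$, and let $F_\ell(z)=\Pi^{\tau^\ell}_z(\sigma^jE_\ell)$. Since the detectors form a POVM, $\sigma^j=\sum_\ell F_\ell(1)$. By~(\ref{eq:series}), $\Lambda(\sigma^j)$ is the sum over $\ell$ of the approximations that Lemma~\ref{lem:sum} gives for $F_\ell(1)$. Lemmas~\ref{lem:growth}, \ref{lem:sum} and~\ref{lem:detector} then yield
\[
\norm{\Lambda(\sigma^j)-\sigma^j}_1\le Ce^{-cd}\sum_\ell\sqrt{\tr\sigma^jE_\ell}\;e^{\beta D(\sigma^j,\tau^\ell)}\le Ce^{-cd}\,k^2\sqrt{2k^2/w_j}.
\]
Multiply by $w_j$ and sum over $j$. The result is at most $2Ck^4e^{-cd}\le\epsilon/3$.
\end{proof}

Algorithm~\ref{alg:main} collects the steps. To put its output in the required format, expand each estimated signature in the Pauli basis. The map $\Ex_{\tau,S}$ sends a Pauli string to a tensor product of Hermitian matrices. Keeping the real parts of the coefficients takes the Hermitian part of the sum, which cannot increase its distance to $\rho$.

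\begin{algorithm}
\caption{Learning a mixture of product states}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE copies of $\rho$, and parameters $k,\epsilon,\omega$
\ENSURE an $\epsilon$-equivalent description of $\rho$
\STATE Run Proposition~\ref{prop:rough} on Pauli outcomes to get $\{Q^a\}$ and the bases $\cB^a_i$.
\STATE For each $a$, run it on outcomes in the bases $\cB^a_i$ to get the centers $\tau^{a,b}$.
\FOR{each label $\ell$ and each set $S$ with $|S|\le d$}
\STATE Estimate $\sig_{\ell,S}(\rho)$ to error $\epsilon/(3\Gamma)$, using Lemma~\ref{lem:estimate}.
\ENDFOR
\STATE Substitute the estimates in~(\ref{eq:Lambda}), and output the Hermitian part $\hat\rho$ of the result.
\end{algorithmic}
\end{algorithm}

With probability at least $0.99$ all steps succeed, and then
\begin{equation}\label{eq:total}
\norm{\hat\rho-\rho}_1\le\frac{2\epsilon}3+(\Gamma+1)\sum_{j:\,w_j<\omega}w_j .
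\end{equation}
The time and the number of copies are $n^{O(d+\log(k/\omega))}$.

If a lower bound $w_{\min}$ is given, we may assume $k\le1/w_{\min}$ and take $\omega=w_{\min}/2$. The sum in~(\ref{eq:total}) is then empty. This proves the first part of Theorem~\ref{thm:main}.

\subsection{Working with Arbitrary Weights}\label{sec:weights}

Light components cannot simply be ignored, because $\Lambda$ may magnify a component that is far from every center. What helps is that $d$ and $\Gamma$ do not depend on $\omega$. This is where we need Proposition~\ref{prop:rough} to return only $k$ elements, with an accuracy that adapts to each weight.

We are therefore free to take $\omega=\epsilon/(6k\Gamma)$. The last term of~(\ref{eq:total}) is then at most $2\Gamma k\omega=\epsilon/3$. Since $\log(k/\omega)=O(\log n\cdot\log(k/\epsilon))$, the second part of Theorem~\ref{thm:main} follows.

\section{Finding Rough Estimates}\label{sec:rough}

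This section proves Proposition~\ref{prop:rough}. The algorithm adds one coordinate at a time and alternates between two objects. From rough estimates, it enumerates small sets of coordinates to build a density that is not too small on any component. From such a density, it expands single samples into new rough estimates. The accuracy of the new estimates does not depend on that of the old ones, so errors do not accumulate.

Let $\mu=\omega/(32k)$, and call $j$ {\em heavy} if $w_j\ge\mu$. When working on $\Sigma^t$, we write $M$ and $P^j$ also for their marginals on the first $t$ coordinates. Note that $w_jP^j\le M$ pointwise.

\subsection{Signature Densities and Expanded Samples}

\begin{Def}[Cover]
A strictly positive distribution $f$ on $\Sigma^t$ {\em covers} $j$ if, for all $\lambda>0$,
\[w_j\Pr_{x\sim P^j}[P^j(x)>\lambda f(x)]\le4/\lambda+\mu/8 .\]
\end{Def}

\begin{Def}[Expanded sample]
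Given such an $f$, the {\em expansion} of $x\in\Sigma^t$ is the product distribution $Q^x$ whose $i$-th factor is the conditional distribution $f(\,\cdot\mid x_1,\dots,x_{i-1})$.
\end{Def}

\begin{Lem}\label{lem:expand}
If $f$ covers $j$, then $w_j\Pr_{x\sim P^j}[D(P^j,Q^x)>s]\le5e^{-s/3}+\mu/8$ for all $s\ge0$.
\end{Lem}

\begin{proof}
Write $P=P^j$, and let $b_i=\sum_{u\in\Sigma}\sqrt{P_i(u)Q^x_i(u)}$. This number is positive and depends only on $x_1,\dots,x_{i-1}$. We use the standard Hellinger martingale
\[
Z=\prod_i\frac{\sqrt{Q^x_i(x_i)/P_i(x_i)}}{b_i}=\frac{\sqrt{f(x)/P(x)}}{\prod_ib_i}.
\]
Under $P$, each factor has conditional mean $1$ given the earlier coordinates. So $\E Z=1$ and $\Pr[Z>\lambda]\le1/\lambda$. If $Z\le\lambda$ and $P(x)\le\lambda f(x)$, then
\[D(P,Q^x)=\sum_i2(1-b_i)\le-2\ln\prod_ib_i\le3\ln\lambda .\]
Take $\lambda=e^{s/3}$.
\end{proof}

Set $R=3\ln(40/\mu)+2$. Let $d_0=O(\log(1/\mu))$ be the least integer with $12e^R2^{-d_0}\le\mu/16$.

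Given a product distribution $Q$ on $\Sigma^t$, extend each unit vector $e_{i,0}=\sqrt{Q_i}$ to an orthonormal basis $\{e_{i,u}\}_{0\le u<|\Sigma|}$ of $\R^\Sigma$. The functions $\phi_\alpha(x)=\prod_ie_{i,\alpha_i}(x_i)$ form an orthonormal basis of $\R^{\Sigma^t}$. Let $|\alpha|$ be the number of nonzero entries of $\alpha$.

\begin{Def}[Signature density]
Let $V_Q$ be the span of the $\phi_\alpha$ with $|\alpha|\le d_0$. A {\em signature density} around $Q$ is a distribution $g=v^2$, where $v$ is a unit vector in $V_Q$. For a list $\cC$ of product distributions, $\cF(\cC)$ is the convex hull of all signature densities around its elements.
\end{Def}

The space $V_Q$ has dimension at most $K=(|\Sigma|n)^{d_0}$. A signature density is a linear combination of at most $K^2$ product functions. So its prefix marginals, and hence expansions of samples, can be computed in time $\poly(K)$.

\begin{Lem}\label{lem:exists}
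If $P$ is a product distribution with $D(P,Q)\le R$, then some signature density $g$ around $Q$ satisfies $\Pr_{x\sim P}[P(x)>2g(x)]\le\mu/16$.
\end{Lem}

\begin{proof}
The numbers $\langle\sqrt P,\phi_\alpha\rangle^2$ form a product distribution on the indices $\alpha$. Under it,
\[\Pr[\alpha_i\ne0]=1-\langle\sqrt{P_i},\sqrt{Q_i}\rangle^2\le\norm{\sqrt{P_i}-\sqrt{Q_i}}_2^2 .\]
Therefore $\E\,2^{|\alpha|}\le e^R$. By Markov's inequality, the projection $\psi$ of $\sqrt P$ onto $V_Q$ satisfies $\norm{\sqrt P-\psi}_2^2\le e^R2^{-d_0}<1$.

Let $g=\psi^2/\norm\psi_2^2$, so that $g\ge\psi^2$. Wherever $P>2g$ we have $(\sqrt P-\psi)^2\ge(1-1/\sqrt2)^2P\ge P/12$. Summing over these points proves the lemma.
\end{proof}

We do not know which signature densities are the right ones. Approximately maximizing the likelihood lets us compete with all of them at once. The next lemma is proved in Appendix~\ref{app:fit}.

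\begin{Lem}\label{lem:fit}
Suppose $\cC$ contains the uniform distribution. Given $x^1,\dots,x^N\in\Sigma^t$, we can find in time $\poly(N,K,|\cC|)$ a strictly positive $f\in\cF(\cC)$ such that $\frac1N\sum_rg(x^r)/f(x^r)\le2$ for every $g\in\cF(\cC)$.
\end{Lem}

\begin{Lem}\label{lem:cover}
Apply Lemma~\ref{lem:fit} to $N=\Theta\big((|\cC|K^2+\ln(3n/\delta))/\mu^2\big)$ fresh samples from $M$. With probability at least $1-\delta/(3n)$, the output $f$ covers every $j$ for which some $Q\in\cC$ has $D(P^j,Q)\le R$.
\end{Lem}

\begin{proof}
The span of $\cF(\cC)$ has dimension at most $|\cC|K^2$. By the Vapnik--Chervonenkis theorem (Appendix~\ref{app:ineq}), with the stated probability the empirical frequency of every set $\{v>0\}$, with $v$ in this span, is within $\mu/16$ of its probability under $M$.

Let $g$ be given by Lemma~\ref{lem:exists} for $P^j$. By Markov's inequality, the set $\{2g>\lambda f\}$ has empirical frequency at most $4/\lambda$. So its mass under $M$, and hence under $w_jP^j$, is at most $4/\lambda+\mu/16$. Finally, $P^j(x)>\lambda f(x)$ implies that $P^j(x)>2g(x)$ or $2g(x)>\lambda f(x)$.
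\end{proof}

\subsection{Identifying a Short List}

Expanded samples give many candidates, and we must reduce them to $k$. For levels $a=1,\dots,A$, where $A=\lceil\log_2(1/\omega)\rceil$, put
\[v_a=2^{-a},\qquad r_a=\sqrt{3\ln(80k/v_a)} .\]
Note that $v_a\ge\omega/2$. From here to the end of the section, distances are measured in the metric $\sqrt D$. A candidate is {\em $a$-popular} if at least a $v_a/2$ fraction of all candidates lie within distance $2r_a$ of it.

\begin{algorithm}
\caption{Rough estimates}\label{alg:rough}
\begin{algorithmic}[1]
\STATE Let $f$ be the distribution on the empty string, and let $m=\lceil(2/\mu)\ln(3kn/\delta)\rceil$.
\FOR{$t=1$ to $n$}
\STATE Draw $m$ samples and expand their first $t-1$ coordinates using $f$.
\STATE Append a uniform $t$-th factor to each expansion. Let $\cC$ consist of the results and the uniform distribution.
\STATE Replace $f$ by the distribution on $\Sigma^t$ given by Lemma~\ref{lem:cover}.
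\ENDFOR
\STATE Draw $\Theta(\omega^{-2}\ln(2kA/\delta))$ samples. Their expansions under $f$ are the candidates.
\FOR{$a=1$ to $A$, and each $a$-popular candidate $Q$ in turn}
\STATE Add $Q$ to the output list if it is farther than $6r_a$ from every element already there.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Proposition~\ref{prop:rough}]
We first show by induction that $f$ covers every heavy $j$. This is trivial on the empty string. Suppose it holds before step $t$, and fix a heavy $j$. Lemma~\ref{lem:expand} with $s=R-2$ shows that a sample from $M$ has an expansion with $D(P^j,Q^x)\le R-2$ with probability at least $w_j-\mu/4\ge\mu/2$. So one of the $m$ samples has this property, except with probability $\delta/(3kn)$. Appending a factor increases $D$ by at most $2$. Lemma~\ref{lem:cover} now shows that the new $f$ covers $j$. The whole loop fails with probability at most $2\delta/3$.

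Now draw a component $j$ and a sample $x$ from it. Use Lemma~\ref{lem:expand} for heavy $j$, and the bound $w_j<\mu$ for the others. The probability that $Q^x$ is farther than $r_a$ from $P^j$ is at most
\[5ke^{-r_a^2/3}+k\mu\le v_a/16+\omega/32\le v_a/8 .\]
By Hoeffding's inequality, except with probability $\delta/3$, the following statements hold at every level $a$.
\begin{enumerate}
\item At most a $3v_a/16$ fraction of the candidates are farther than $r_a$ from all components.
\item If $w_j\ge v_a$, then at least a $13v_a/16$ fraction of the candidates are within $r_a$ of $P^j$.
\end{enumerate}

By the first statement, every $a$-popular candidate is within $3r_a$ of some component. Assign each list element to such a component, using the level at which it was added. Suppose two elements had the same component, and the later one was added at level $a$. Since $r_a$ increases with $a$, they would be within $6r_a$ of each other, which the algorithm forbids. So the list has at most $k$ elements.

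Finally, let $w_j\ge\omega$, and let $a\ge1$ be the least level with $v_a\le w_j$. Then $a\le A$ and $v_a\ge w_j/2$. By the second statement, some $a$-popular candidate is within $r_a$ of $P^j$. Hence some list element $Q$ is within $7r_a$ of $P^j$, and
\[D(P^j,Q)\le147\ln(160k/w_j)\le C_0\ln(2k/w_j).\]
The running time is polynomial in $K$, $1/\mu$ and $\log(1/\delta)$, as claimed.
\end{proof}

\section{General Case}\label{sec:general}

Now let each site have dimension $q$. Lemmas~\ref{lem:site}, \ref{lem:growth} and~\ref{lem:sum} do not depend on the dimension. The only real change is in the centers, because a site can now have small eigenvalues at several different scales. We find the basis one vector at a time, and the following lemma bounds the cost of splitting off one vector.

\begin{Lem}\label{lem:pinch}
Let $A\succeq0$, and let $v$ be a unit vector with $\langle v,Av\rangle>0$. Put $\Pi=vv^\dagger$ and $A'=\Pi A\Pi+(I-\Pi)A(I-\Pi)$. Then
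\[\norm{\sqrt A-\sqrt{A'}}_2^2\le4\norm{(I-\Pi)Av}_2^2\,/\,\langle v,Av\rangle .\]
\end{Lem}

\begin{proof}
In a basis starting with $v$, write $\sqrt A=\begin{pmatrix}\alpha&x^\dagger\\x&B\end{pmatrix}$. Then $\alpha>0$ and $B\succeq xx^\dagger/\alpha$. The diagonal blocks of $A$ are $p=\alpha^2+\norm x_2^2=\langle v,Av\rangle$ and $B^2+xx^\dagger$. Its off-diagonal block is $u=(\alpha I+B)x$, which represents $(I-\Pi)Av$. We have
\[\norm u_2\norm x_2\ge x^\dagger u\ge\norm x_2^2\,p/\alpha\ge\norm x_2^2\sqrt p,\]
so $\norm x_2^2\le\norm u_2^2/p$. Also $(\sqrt p-\alpha)^2\le\norm x_2^2$. The Powers--St{\o}rmer inequality gives $\norm{\sqrt{B^2+xx^\dagger}-B}_2^2\le\norm x_2^2$. Adding the four blocks proves the lemma.
\end{proof}

For each dimension $r\le q$, fix a POVM $\{N_y\}$ on $\mathbb C^r$ that spans the Hermitian matrices. Fix also Hermitian matrices $N^*_y$ with $A=\sum_y\tr(AN_y)N^*_y$ for all $A$. Let $C_1\ge1$ bound all the norms $\norm{N^*_y}$.

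\begin{Def}[(General) Center]
A label is a sequence $\ell=(a_1,\dots,a_q)$, built in $q$ stages. At stage $s<q$, each site has a subspace $V_s$ of dimension $q-s+1$, determined by $a_1,\dots,a_{s-1}$ and starting from $V_1=\mathbb C^q$. The site is measured with the POVM consisting of $\{N_y\}$ on $V_s$ and the projector onto $V_s^\perp$. Proposition~\ref{prop:rough} is run on the outcomes, and $a_s$ selects an element $Q^{(s)}$ of its list. At site $i$, let $v_s\in V_s$ be a top eigenvector of $\hat A_s=\sum_yQ^{(s)}_i(y)N^*_y$, and let $V_{s+1}$ be the orthogonal complement of $v_s$ in $V_s$.

At stage $q$, each site is measured in its basis $v_1,\dots,v_q$, where $v_q$ spans $V_q$. The index $a_q$ selects an element $Q^{(q)}$ of the resulting list. The center $\tau^\ell$ is diagonal in these bases, with diagonal $Q^{(q)}$.
\end{Def}

\begin{Lem}\label{lem:center-general}
Let $\sigma$ be a product state, and let $P^{(s)}$ be its outcome distribution at stage $s$ of the label $\ell$. Then $D(\sigma,\tau^\ell)\le C_q\sum_sD(P^{(s)},Q^{(s)})$, where $C_q$ depends only on $q$.
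\end{Lem}

\begin{proof}
Fix a site and drop its index. Let $h_s=\norm{\sqrt{P^{(s)}}-\sqrt{Q^{(s)}}}_2$. For $s<q$, let $A$ be the compression of $\sigma$ to $V_s$, and define $A'$ as in Lemma~\ref{lem:pinch} with $v=v_s$. We claim that
\begin{equation}\label{eq:step}
\norm{\sqrt A-\sqrt{A'}}_2^2\le288q^2C_1^2h_s^2 .
\end{equation}
The left side is at most $2\tr A$. So we may assume that $\tr A>0$ and $h_s\le\sqrt{\tr A}/(12qC_1)$. The outcomes $N_y$ have total probability $\tr A$, so by Cauchy--Schwarz,
\[
\eta:=\norm{A-\hat A_s}\le C_1\big(2h_s\sqrt{\tr A}+h_s^2\big)\le3C_1h_s\sqrt{\tr A}\le\frac{\tr A}{4q}.
\]
Since $v$ is a top eigenvector of $\hat A_s$, we have $\langle v,Av\rangle\ge\tr A/q-2\eta\ge\tr A/(2q)$ and $\norm{(I-\Pi)Av}_2\le\eta$. Lemma~\ref{lem:pinch} bounds the left side of~(\ref{eq:step}) by $72qC_1^2h_s^2$, which proves the claim.

Replacing $A$ by $A'$ for $s=1,\dots,q-1$ in turn transforms $\sigma$ into its diagonal part in the basis $v_1,\dots,v_q$. That part is $P^{(q)}$, whose square root is at distance $h_q$ from $\sqrt{\tau^\ell}$. The triangle inequality and a sum over the sites finish the proof.
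\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
There are at most $k^q$ labels. We run Proposition~\ref{prop:rough} at most $qk^q$ times, with $\delta=1/(200qk^q)$.

In the detector for $\ell$, each site performs each of the $q$ stage measurements with probability $1/(8q)$, and outputs $\perp$ with probability $7/8$. Put $e_\ell(y)=1$ if, for every $s$, the rule $\sel$ for the thinned stage-$s$ list maps the stage-$s$ outcomes to $a_s$. Thinning now keeps a coordinate with probability $1/(8q)$. The stage-$s$ measurement depends only on $a_1,\dots,a_{s-1}$. So summing over $a_q$, then over $a_{q-1}$, and so on, gives $\sum_\ell E_\ell=I$.

Apply Lemma~\ref{lem:select} at the stage where $D(P^{(s)},Q^{(s)})$ is largest, and use Lemma~\ref{lem:center-general} in place of Lemma~\ref{lem:center}. This proves Lemma~\ref{lem:detector} with $\beta$ depending on $q$. In Lemma~\ref{lem:estimate} and in the output, replace the Pauli matrices by a fixed orthogonal basis of Hermitian matrices. This changes only the constant $36$. Sections~\ref{sec:equiv} and~\ref{sec:weights} now apply with $\Gamma=k^q(3n)^d$ and $d=\lceil c^{-1}\ln(6Ck^{q+2}/\epsilon)\rceil$.
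\end{proof}

\appendix
\section{Full Proofs}

\subsection{Proof of Lemma~\ref{lem:select}}\label{app:select}

\begin{proof}
Define the antisymmetric statistic and the rule
\[
T(a,a')=\sum_i\frac{\sqrt{Q^a_i(y_i)}-\sqrt{Q^{a'}_i(y_i)}}{\sqrt{Q^a_i(y_i)}+\sqrt{Q^{a'}_i(y_i)}},
\qquad \sel(y)=\arg\min_a\max_{a'}T(a',a),
\]
where $0/0=0$ and ties go to the least index. Write $D_a=D(P,Q^a)$, and let $a^*$ minimize $D_a$. We claim that
\begin{equation}\label{eq:mgf}
\E_P\,e^{T(a,a^*)/32}\le\exp\big(D_{a^*}/2-D_a/1024\big).
\end{equation}

Fix a coordinate $i$. Let $p,r,s$ be the square roots of $P_i,Q^{a^*}_i,Q^a_i$, and let $\psi=(s-r)/(s+r)$. Put $u=\norm{p-r}_2$ and $v=\norm{r-s}_2$. Pointwise, $|\psi|\le1$ and $r|\psi|\le|r-s|$, and
\[
r^2\psi=-\tfrac14\big[(r^2-s^2)+(r-s)^2(2-\psi)\big],\qquad|p^2-r^2|\,|\psi|\le(p-r)^2+2|p-r|\,|r-s| .
\]
Summing over the alphabet gives $\E_P\psi\le u^2+2uv-v^2/4\le9u^2-v^2/8$. From $p^2\le2(p-r)^2+2r^2$ we also get $\E_P\psi^2\le2u^2+2v^2$. Now use $e^x\le1+x+x^2$ for $|x|\le1$, and then $v^2\ge\frac12\norm{p-s}_2^2-u^2$:
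\[
\ln\E_Pe^{\psi/32}\le\frac1{32}\Big(10u^2-\frac{v^2}{16}\Big)\le\frac{u^2}2-\frac{\norm{p-s}_2^2}{1024}.
\]
The coordinates are independent, so summing over $i$ proves~(\ref{eq:mgf}).

If $\sel(y)=a$, then $T(a^*,a)\le\max_{a'}T(a',a)\le\max_{a'}T(a',a^*)$. So $T(a,a^*)+T(a',a^*)\ge0$ for some $a'$. For a fixed $a'$, Markov's inequality, Cauchy--Schwarz and~(\ref{eq:mgf}) bound the probability of this event by
\[
\E_P\,e^{(T(a,a^*)+T(a',a^*))/64}\le\exp\big(D_{a^*}/2-D_a/2048\big).
\]
A union bound over $a'$ completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:fit}}\label{app:fit}

\begin{proof}
Start with $f$ uniform, which belongs to $\cF(\cC)$. For $Q\in\cC$, let $\Phi_Q(x)$ be the vector $(\phi_\alpha(x))_{|\alpha|\le d_0}$, and let
\[B_Q=\frac1N\sum_r\frac{\Phi_Q(x^r)\Phi_Q(x^r)^{\top}}{f(x^r)} .\]
The required inequality holds for all signature densities around $Q$ exactly when $B_Q\preceq2I$. If this is true for all $Q$, then by linearity we are done. Otherwise, symmetric Gaussian elimination finds a signature density $g$ for which the ratios $z_r=g(x^r)/f(x^r)$ have average $\bar z>2$.

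In that case replace $f$ by $(1-\theta)f+\theta g$, where $\theta=1/(4N\bar z)$. The new $f$ is strictly positive and lies in $\cF(\cC)$. We have $\ln(1+x)\ge x-x^2$ for $x\ge-1/2$, and $\frac1N\sum_r(z_r-1)^2\le\frac1N\sum_rz_r^2\le N\bar z^2$. So the average log-likelihood $\frac1N\sum_r\ln f(x^r)$ increases by at least
\[\theta(\bar z-1)-\theta^2N\bar z^2\ge\frac1{8N}-\frac1{16N}=\frac1{16N}.\]
It starts at $-t\ln|\Sigma|$ and is never positive. Hence there are at most $16Nn\ln|\Sigma|$ iterations.
\end{proof}

\section{Standard Inequalities}\label{app:ineq}

\begin{theorem}[Vapnik--Chervonenkis, cf.~\cite{DL}]
There is an absolute constant $C$ with the following property. Let $V$ be an $r$-dimensional space of real functions on a finite set, and draw $N\ge C(r+\ln(1/\delta))/\eta^2$ independent samples from any distribution on that set. With probability at least $1-\delta$, for every $v\in V$ the empirical frequency of $\{v>0\}$ is within $\eta$ of its probability.
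\end{theorem}

\begin{theorem}[Hadamard's three circles]
Let $H$ be analytic on a neighborhood of the annulus $1\le|\zeta|\le2$. Suppose $|H|\le U$ on the inner circle and $|H|\le Ue^B$ on the outer circle. Then $|H(\zeta)|\le Ue^{B\log_2|\zeta|}$ throughout the annulus.
\end{theorem}

\begin{theorem}[Powers--St{\o}rmer~\cite{PS}]
If $A,B\succeq0$, then $\norm{\sqrt A-\sqrt B}_2^2\le\norm{A-B}_1$.
\end{theorem}

\begin{Lem}[Operator Cauchy--Schwarz]
Let $M_y\succeq0$ with $\sum_yM_y=\lambda I$, and let $E=\sum_yc_yM_y$ for complex numbers $c_y$. Then $EE^\dagger\preceq\lambda\sum_y|c_y|^2M_y$.
\end{Lem}

\begin{proof}
Write $E=RC$, where $R$ is the block row $(c_y\sqrt{M_y})_y$ and $C$ is the block column $(\sqrt{M_y})_y$. Then $\norm C^2=\lambda$, so $EE^\dagger=RCC^\dagger R^\dagger\preceq\lambda RR^\dagger$.
\end{proof}

\end{document}
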